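# The weight–monodromy conjecture and independence of ℓ in low degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the weight–monodromy conjecture for every smooth projective variety of degree at most $d$ over a $p$-adic field, provided that $p$ exceeds an explicit function of $d$ alone. There is no condition on the dimension, the field or the reduction. In the same range, the Frobenius-semisimple Weil–Deligne representation on each cohomology group is independent of $\ell$. We also treat $\ell=p$. The main tool is an explicit Ax–Kochen–Ershov lifting principle, which shows that a variety of bounded dimension and degree has the same $\ell$-adic Galois representations as a variety over $\mathbb F_q((u))$.

## 1. Introduction

Let $K$ be a finite extension of $\mathbb Q_p$, with residue field $k=\mathbb F_q$ and Weil group $W_K$. Let $X$ be smooth and projective over $K$. Write $H^i_\ell(X)$ for the Weil–Deligne representation over $\overline{\mathbb Q}_\ell$ attached to $H^i(X_{\overline K},\mathbb Q_\ell)$. For $\ell=p$ this is Fontaine's construction [Fo].

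A Weil–Deligne representation is *pure of weight $i$* if, for each $j$, the eigenvalues of a geometric Frobenius lift on the $j$-th graded piece of its monodromy filtration are algebraic numbers with all complex absolute values $q^{(i+j)/2}$. We consider two conjectures.

* **Weight–monodromy** (Deligne [De1]). $H^i_\ell(X)$ is pure of weight $i$.
* **Independence of $\ell$** (Serre–Tate [ST], Fontaine [Fo]). The Frobenius semisimplification of $H^i_\ell(X)\otimes_\iota\mathbb C$ is independent of $\ell$ and of $\iota:\overline{\mathbb Q}_\ell\simeq\mathbb C$.

### Previous results

Both conjectures hold in equal characteristic [De2, Te, It1, CL, LZ].

In mixed characteristic, weight–monodromy is known for good reduction, for abelian varieties, and for $i\le2$ (Grothendieck, Rapoport–Zink [RZ], de Jong [dJ]). Beyond this, the known results concern special classes of varieties:

* certain threefolds and $p$-adically uniformized varieties (T. Ito [It2]);
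* parts of the cohomology of certain Shimura varieties (for example [TY]);
* set-theoretic complete intersections in smooth projective toric varieties (Scholze [Sc]), with a version for $\ell=p$ by Binda–Kato–Vezzani [BKV];
* complete intersections in abelian varieties (Wear [We]);
* hyper-Kähler varieties (K. Ito–Zou [IZ]).

Independence of $\ell$ is known for the alternating sum of traces (Ochiai [Oc]). For traces on a single $H^i$ it is known when the Künneth projector is algebraic (T. Saito [Sa]). See [IZ] for abelian and hyper-Kähler varieties. Both conjectures are open for general threefolds.

### New results

Put
$$\tau(m)=2^{2^{4^m}},\qquad \mu(r,d)=(r+1)\binom{r+d}{d}.$$
Throughout, $d\ge2$. In Theorems A, B and C, the variety $X\subset\mathbb P^r_K$ is smooth, projective and geometrically connected, of dimension $n$ and degree at most $d$.

**Theorem A.** *Suppose that*
$$p>\tau\big((2d^2)^{d+1}\big)\qquad\text{or}\qquad p>\tau\big(\mu(2n+1,d)\big).$$
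*Then both conjectures hold for $X$, for all $i$ and all $\ell\ne p$. In particular, each local factor $\det(1-t\,\mathrm{Frob}\mid H^i(X_{\overline K},\mathbb Q_\ell)^{I_K})$ lies in $\mathbb Q[t]$ and is independent of $\ell\neq p$.*

**Theorem B.** *There is a constant $C(n,d)$ such that, for $p>C(n,d)$, both conjectures hold for $X$ with $\ell=p$ included. For weight–monodromy, the constant can be chosen to depend only on $d$.*

The bounds are chosen before $K$ and $X$. For each prime above the bound, the theorems therefore cover arbitrarily bad reduction over arbitrarily ramified fields.

For example, smooth Fano $n$-folds in characteristic zero have pluri-anticanonical embeddings of bounded degree [KMM]. So both conjectures hold for all of them once $p$ exceeds a constant depending only on $n$.

Theorem A rests on a lifting theorem. Let $S=W(k)[[u]]$ and $A=S[1/u]$. A uniformizer $\pi$ of $K$ gives a surjection $A\to K$ with $u\mapsto\pi$. Reduction modulo $p$ gives a surjection $A\to k((u))$.

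**Theorem C.** *If $p>\tau(\mu(r,d))$, there is a smooth projective $A$-scheme $\mathcal X\subset\mathbb P^r_A$ with $\mathcal X\otimes_AK=X$.*

*Put $X^\flat=\mathcal X\otimes_Ak((u))$. For $\ell\neq p$, the étale cohomology groups of $X$ and $X^\flat$ with coefficients in $\mathbb Z/\ell^j$, $\mathbb Z_\ell$ or $\mathbb Q_\ell$ are tamely ramified. They correspond under an isomorphism of the tame Galois groups of $K$ and $k((u))$ over $\mathrm{Gal}(\bar k/k)$, which is independent of $\ell$.*

The same method improves the bound in the Ax–Kochen theorem [AK] itself.

**Theorem D.** *If $p>\tau(d^{4d})$, every form of degree $d$ over $K$ in more than $d^2$ variables has a nontrivial zero.*

The best general bound I know of is Brown's [Br] for $\mathbb Q_p$. With $\uparrow$ denoting right-associated exponentiation, it is $2\uparrow2\uparrow2\uparrow2\uparrow2\uparrow d\uparrow11\uparrow(4d)$. Ours is $2\uparrow2\uparrow4\uparrow d\uparrow(4d)$.

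We do not prove the two conjectures for primes below our bounds, and we do not prove that Frobenius acts semisimply. Some bound on $p$ is necessary in Theorem C, since its conclusion forces tameness.

### Origin of the method

The guiding idea is that of Schoutens [Sch]. He uses the Ax–Kochen–Ershov principle to replace mixed characteristic data of bounded degree by equal characteristic data. This gives the homological conjectures of commutative algebra for large $p$.

Our conclusions are not first-order statements, so we need a transfer that also carries Galois actions. We obtain it by replacing his common subring of two ultraproducts with the single ring $A$, which maps onto both fields.

The elimination of one variable at a time in §3 is in the spirit of Cohen [Co]. The use of toroidalization in §6 follows Denef's proof of the Ax–Kochen theorem [Den]. Comparing two degenerations through a common log special fibre is a known device; see [Na, CL].

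## 2. The ring $A$

Let $F$ be either $K$ or $k((u))$. Let $\theta:A\to F$ be the surjection above, and put $\varpi=\theta(u)$. Then $\varpi$ is a uniformizer and $\theta(S)=\mathcal O_F$.

Let $e$ be prime to $p$, and let $k'/k$ be a finite extension containing the $e$-th roots of unity. Put
$$v=u^{1/e},\qquad S'=W(k')[[v]],\qquad A'=S'[1/v].$$
We call $A'$ a *standard cover*. It is finite étale and Galois over $A$, say with group $G$.

The ring $F'=A'\otimes_AF$ is the field obtained by adjoining $\varpi^{1/e}$ to the unramified extension of $F$ with residue field $k'$. The map $\theta':A'\to F'$ is $G$-equivariant, and it maps $S'$ onto $\mathcal O_{F'}$.

Let $\operatorname{ord}$ be the normalized valuation of $F'$. Since $v$ is a prime element of the regular local ring $S'$,
$$\text{each unit of }A'\text{ is }v^j\varepsilon\text{ with }j\in\mathbb Z,\ \varepsilon\in S'^\times,\quad\text{and}\quad\operatorname{ord}\theta'(v^j\varepsilon)=j.\tag{1}$$

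**Lemma 2.1.** *Every connected finite étale $A$-algebra embeds in a standard cover. The map $\theta$ identifies the tame Galois group of $F$ with $\pi_1(\operatorname{Spec}A)$, compatibly with the maps to $\mathrm{Gal}(\bar k/k)$.*

*Proof.* The generic point of the divisor $u=0$ in $\operatorname{Spec}S$ has characteristic zero. So every finite étale cover of $\operatorname{Spec}A$ is tame along that divisor.

By Abhyankar's lemma [SGA1, XIII, 5.2–5.3], there is an $e$ prime to $p$ such that the pullback of the cover extends to a finite étale cover of $\operatorname{Spec}S[u^{1/e}]$. This ring is henselian local, so the extended cover splits after a finite extension of $k$. This proves the first assertion.

Choose compatible roots of $u$ and of $\varpi$. The union of the fields $F'$ is the maximal tame extension of $F$, and $\mathrm{Gal}(F'/F)=G$ at each level. This proves the second assertion. ∎

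**Corollary 2.2.** *Let $f:\mathcal X\to\operatorname{Spec}A$ be smooth and proper, and let $\ell\ne p$. The cohomology groups of its geometric fibres over $K$ and over $k((u))$, with coefficients in $\mathbb Z/\ell^j$, $\mathbb Z_\ell$ or $\mathbb Q_\ell$, are tame. They are isomorphic as representations of $\pi_1(\operatorname{Spec}A)$.*

*Proof.* The prime $\ell$ is invertible in $A$. By smooth and proper base change, $R^if_*\mathbb Z/\ell^j$ is locally constant, and its stalks are the cohomology groups of the fibres. Apply Lemma 2.1 and pass to the limit over $j$. ∎

## 3. An explicit lifting principle

For a polynomial $f$ with integer coefficients, let $\|f\|$ be the sum of the absolute values of its coefficients. We say that $f$ has *size at most $s$* if $\deg f\le s$ and $\|f\|\le2^s$.

The norm of a row or column of polynomials is the sum of the norms of its entries. The norm of a determinant is at most the product of the norms of its rows, and likewise for its columns.

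Call $a\in A^m$ **$s$-good** if $f(a)$ is zero or a unit of $A$ for every $f\in\mathbb Z[x_1,\dots,x_m]$ of size at most $s$. For such $a$ and $f$,
$$f(\theta a)=0\ \Rightarrow\ f(a)=0,\qquad f(\theta a)\ne0\ \Rightarrow\ f(a)\in A^\times.\tag{2}$$
The definition of goodness does not involve $\theta$.

**Lemma 3.1.** *Let $s\ge1$ be an integer, let $a\in A^m$ be $3s^2$-good, and let $b\in F$. There is $\tilde b\in A$ such that $\theta(\tilde b)=b$ and $(a,\tilde b)$ is $s$-good.*

*Proof.* Consider the finitely many $f\in\mathbb Z[x,T]$ of size at most $s$. Each coefficient of $f(a,T)$ is zero or a unit. So each nonzero $f(a,T)$ is a unit times a monic polynomial.

Let $\Sigma$ be the set of all roots of these nonzero polynomials in an algebraic closure of $\operatorname{Frac}A$. It is finite and Galois-stable, and its elements are integral over $A$. If $\Sigma$ is empty, any lift of $b$ works. Assume it is not empty.

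*Step 1: nonzero differences of elements of $\Sigma$ are units of $A[\Sigma]$.*

Take $f,g$ of size at most $s$, possibly equal, such that $f(a,T)$ and $g(a,T)$ are nonconstant. Delete from $f$ all terms of $T$-degree greater than $\deg f(a,T)$, and do the same for $g$. Put
$$R(x,Y)=\operatorname{Res}_T\big(f(x,T),\,g(x,T+Y)\big).$$
The Sylvester matrix has at most $s$ rows of norm at most $2^s$, and at most $s$ further rows of norm at most $2^{2s}$. Its entries have degree at most $s$. So $R$ has size at most $3s^2$, and each coefficient of $R(a,Y)$ is zero or a unit.

Let $\alpha_i$ and $\beta_j$ be the roots of $f(a,T)$ and $g(a,T)$, with multiplicity. Then
$$R(a,Y)=(\text{unit})\cdot\prod_{i,j}(Y+\alpha_i-\beta_j).$$
Its lowest nonzero coefficient is a unit times the product of the nonzero differences $\alpha_i-\beta_j$. Hence each of these differences is a unit.

*Step 2: $\Sigma$ lies in a standard cover.*

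Let $\alpha\in\Sigma$. Its minimal polynomial lies in $A[T]$, because $A$ is normal. It is separable, because $\operatorname{Frac}A$ has characteristic zero. Its roots lie in $\Sigma$, so by Step 1 its discriminant is a unit of $A[\Sigma]$, and hence of $A$.

Thus $A[\alpha]$ is connected and finite étale over $A$. By Lemma 2.1, $\Sigma$ is contained in one standard cover $A'$. We use the notation of §2 for this cover.

It now suffices to find a lift $\tilde b\in A$ of $b$ such that
$$\tilde b-\beta\in A'^\times\cup\{0\}\quad\text{for all }\beta\in\Sigma.\tag{3}$$
Indeed, each $f(a,\tilde b)$ is then zero or an element of $A\cap A'^\times=A^\times$.

*Step 3: the case $b=\theta'(\alpha)$ for some $\alpha\in\Sigma$.*

By Step 1, $\theta'$ is injective on $\Sigma$. Since $b$ is fixed by $G$, so is $\alpha$. Therefore $\alpha\in A$, and $\tilde b=\alpha$ satisfies (3).

*Step 4: the case $b\notin\theta'(\Sigma)$.*

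Choose $\alpha\in\Sigma$ for which $h=\operatorname{ord}(b-\theta'\alpha)$ is maximal. For $\gamma\in G$ we have $\operatorname{ord}(b-\theta'\gamma\alpha)=h$, and so $\operatorname{ord}\theta'(\gamma\alpha-\alpha)\ge h$. By Step 1 and (1), $\gamma\alpha-\alpha\in v^hS'$. Hence the coset $\alpha+v^hS'$ is $G$-stable.

Since $S'\to\mathcal O_{F'}$ is surjective, this coset contains an element $y$ with $\theta'(y)=b$.

The trace $W(k')\to W(k)$ is surjective and $p\nmid e$. So we may choose $\eta\in W(k')$ of trace $1/e$, and then $\sum_{\gamma\in G}\gamma(\eta)=1$. Put
$$\tilde b=\sum_{\gamma\in G}\gamma(\eta)\,\gamma(y).$$
This element is $G$-invariant, so it lies in $A$. It also lies in $\alpha+v^hS'$, and it lifts $b$.

We check (3). Let $\beta\in\Sigma$.

* Suppose $\alpha-\beta\notin v^hS'$. By Step 1 and (1), $\alpha-\beta=v^j\varepsilon$ with $j<h$ and $\varepsilon\in S'^\times$. Then $\tilde b-\beta\in v^j(\varepsilon+vS')$, which consists of units of $A'$.
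* Suppose $\alpha-\beta\in v^hS'$. Then $\tilde b-\beta=v^hz$ with $z\in S'$. By maximality of $h$, we have $\operatorname{ord}(b-\theta'\beta)\le h$. So $\theta'(z)$ is a unit of $\mathcal O_{F'}$, and therefore $z\in S'^\times$. ∎

**Proposition 3.2.** *Suppose $3s\le2^{2^m}$ and $p>\tau(m)$. Then every $b\in F^m$ has an $s$-good lift in $A^m$. The coordinates can be lifted one after another, using either of the two fields $F$ at each step.*

*Proof.* Put $s_0=s$ and $s_{j+1}=3s_j^2$. Then $3s_m=(3s)^{2^m}\le2^{4^m}$, so $p>2^{s_m}$. Every nonzero integer of absolute value at most $2^{s_m}$ is therefore a unit of $A$. This says that the empty tuple is $s_m$-good. Now apply Lemma 3.1 $m$ times. ∎

**Proof of Theorem D.** Setting extra variables to zero, we may assume that there are $d^2+1$ variables. The universal form $\sum_\nu x_\nu z^\nu$ of degree $d$ is a polynomial in
$$m=\binom{d^2+d}{d}+d^2+1\le d^{4d}$$
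variables $(x,z)$, and it has size at most $m$. We use Proposition 3.2 with $s=m$.

First lift the coefficients of the given form from $K$ to $A$. The reduction modulo $p$ of the lifted form has a nontrivial zero, because $k((u))$ is a $C_2$ field [La]. Now lift the coordinates of this zero to $A$.

By (2), the result is a zero of the lifted form, and one of its coordinates is a unit. Its image over $K$ is the required zero. ∎

## 4. Proof of Theorem C

We may assume $c=r-n\ge1$. Put $m=\mu(r,d)$.

**Equations.** A smooth variety of degree at most $d$ is cut out as a scheme by forms of degree $d$ [Mu, Theorem 1]. That is, $\mathcal I_X(d)$ is globally generated.

In fact $r+1$ general sections generate it. On $\mathbb P^r\setminus X$ it is a line bundle on a variety of dimension $r$. Its restriction to $X$ is a bundle of rank $c$ on a variety of dimension $n$. In both cases, rank plus dimension is at most $r+1$. Since $K$ is infinite, the sections can be chosen over $K$.

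Let $f_0,\dots,f_r$ be the universal forms of degree $d$ in $z_0,\dots,z_r$. Their coefficients are $m$ independent variables $x$. We have shown that $X$ is defined by these forms at some value $x=b\in K^m$.

**Two matrices.** Consider the following two systems of forms in $z$:

1. the $f_i$, together with all $c\times c$ minors of $(\partial f_i/\partial z_j)$;
2. the $f_i$, together with $n$ linear forms with new indeterminate coefficients $\lambda$.

All these forms have degree at most $rd$. Put $t=(r+1)rd$.

We use Macaulay's criterion. Over a field, forms of degree at most $rd$ have no common geometric zero in $\mathbb P^r$ if and only if their ideal contains all forms of degree $t$. For the nontrivial direction, pass to the algebraic closure. Then $r+1$ general elements of degree $rd$ in the ideal form a regular sequence, and the quotient by this sequence vanishes in degrees above $(r+1)(rd-1)$.

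For each system, form the matrix whose columns are the coefficient vectors of all monomial multiples of degree $t$ of its forms. Call these matrices $M_1$ and $M_2$. They have $\rho=\binom{t+r}{r}$ rows. Their entries lie in $\mathbb Z[x,\lambda]$ and have degree at most $r$.

Each row of the Jacobian matrix has norm at most $md$. So each column of $M_1$ or $M_2$ has norm at most $(md)^r$. Hence every $\rho\times\rho$ minor has size at most $mdr\rho$.

Since $\binom{r+d}{d}\ge rd+1$, we have $m\ge t+r+1$. This gives
$$\rho\le(t+1)^r\le m^r,\qquad rd\le m,\qquad m\ge\max(6,r+3).$$
So the minors have size at most $s=m^{r+2}$, and
$$3s\le m^m\le2^{m^2}\le2^{2^m}.$$
By Proposition 3.2, $b$ has an $s$-good lift $a\in A^m$. Let $V\subset\mathbb P^r_A$ be defined by the $f_i$ at $x=a$. Then $V\otimes_AK=X$.

**Local structure of $V$.** Since $X$ is smooth of codimension $c$, system 1 has no zero at $x=b$. So some $\rho\times\rho$ minor of $M_1(b)$ is nonzero. By (2), the same minor of $M_1(a)$ is a unit.

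Thus the Jacobian matrix has rank at least $c$ at every point of $V$. By Euler's relation, the same is true in affine coordinates.

It follows that $V$ is covered by open sets $U\subset\mathbb P^r_A$ in which $c$ of the equations define a smooth $A$-scheme $Z_U\supset V\cap U$ of relative dimension $n$. The scheme $Z_U$ is regular, so after shrinking $U$ we may assume it is integral.

If the generic fibre of $V\cap U$ over $A$ has dimension $n$, then $V\cap U$ contains the generic point of $Z_U$. In that case $V\cap U=Z_U$ as schemes.

Let $\mathcal X\subset V$ be the open set where $V$ is smooth over $A$ of relative dimension $n$. If $\mathcal X$ meets $U$, then by flatness the generic fibre of $V\cap U$ has dimension $n$, and so $V\cap U\subset\mathcal X$. Therefore $\mathcal X$ is open and closed in $V$. It is nonempty provided the generic fibre of $V$ has dimension at least $n$.

**Nonemptiness.** Since $\dim X=n$, system 2 has a zero at $x=b$ over the algebraic closure of $K(\lambda)$. So all $\rho\times\rho$ minors of $M_2(b,\lambda)$ vanish in $K[\lambda]$.

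Apply (2) to the coefficient of each monomial in $\lambda$. It shows that these minors of $M_2(a,\lambda)$ vanish in $A[\lambda]$. Hence the generic fibre of $V$ meets the generic linear subspace of codimension $n$. It therefore has dimension at least $n$.

**Conclusion.** The scheme $\mathcal X$ is nonempty, smooth and projective over the connected scheme $\operatorname{Spec}A$, so all its fibres are nonempty. Its fibre over $K$ is open and closed in the connected scheme $X$, and so equals $X$. The assertions on cohomology follow from Lemma 2.1 and Corollary 2.2. ∎

## 5. Proof of Theorem A

Let $W_K^+\subset W_K$ be the set of elements that induce a strictly positive power of geometric Frobenius. Purity is insensitive to finite extensions of $K$. A direct sum is pure of weight $i$ exactly when its summands are.

**Lemma 5.1.** *Two complex Weil–Deligne representations that are pure of weight $i$, and have the same traces on $W_K^+$, have isomorphic Frobenius semisimplifications.*

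*Proof.* Call the representations $V$ and $V'$. The linear span of the image of $W_K^+$ in $\operatorname{End}V\times\operatorname{End}V'$ is closed under multiplication and contains a Frobenius lift $\Phi$. By Cayley–Hamilton it contains $1$ and $\Phi^{-1}$. So it contains the image of all of $W_K$.

Thus the traces agree on $W_K$, and the semisimplified representations of $W_K$ are isomorphic. A semisimple representation of $W_K$ has, up to isomorphism, at most one monodromy operator making it pure of a given weight [TY, Lemma 1.4]. ∎

It therefore suffices to prove purity, and to prove that the traces on $W_K^+$ are rational and independent of $\ell$. We use the equal characteristic theorem:

> **(E)** Let $Y$ be smooth and projective over $k((u))$. For $\ell\ne p$, the representation $H^i_\ell(Y)$ is pure of weight $i$ [De2, 1.8.4; Te; It1]. The trace of each element of the Weil group on it is rational and independent of $\ell\neq p$ [LZ, Theorem 1.4; CL].

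**The second bound.** Suppose $p>\tau(\mu(2n+1,d))$. A general linear projection over $K$, or a linear inclusion, embeds $X$ in $\mathbb P^{2n+1}_K$ with the same degree. Apply Theorem C, and then apply (E) to $X^\flat$.

**The first bound.** Suppose $p>\tau((2d^2)^{d+1})$. Replace $\mathbb P^r$ by the linear span of $X$. The codimension then satisfies $c\le d-1$. We may assume $c\ge1$.

If $r<2d(d-1)$, then
$$\mu(r,d)\le(r+1)^{d+1}\le(2d^2)^{d+1}.$$
So Theorem C and (E) apply again.

If $r\ge2d(d-1)$, then $\deg X\le r/(2c)$. By Bertram–Ein–Lazarsfeld [BEL, Corollary 3], a smooth variety in characteristic zero satisfying this inequality is a complete intersection. This holds over $K$, because the minimal number of generators of the homogeneous ideal is unchanged by field extension.

Scholze's theorem [Sc, Theorem 9.6] gives purity for smooth complete intersections. For $i\ne n$, the group $H^i$ is $0$ or $\mathbb Q_\ell(-i/2)$. The alternating sum of the traces of any $\sigma\in W_K^+$ is rational and independent of $\ell\ne p$ [Oc, Theorem B; Sa, Theorem 0.1]. Hence so is the trace on $H^n$. ∎

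## 6. The case $\ell=p$

Say that a smooth projective $K$-scheme $Y$ has **property (P)** if the following hold for every $i$:

* $H^i_p(Y)$ is pure of weight $i$;
* each $\sigma\in W_K^+$ has the same rational trace on $H^i_\ell(Y)$ for all primes $\ell$, including $p$.

Call an $S$-scheme *strictly semistable* if it is Zariski locally smooth over a scheme of the form $\operatorname{Spec}S[y_0,\dots,y_j]/(y_0\cdots y_j-u)$.

**Lemma 6.1.** *Let $\mathcal Y$ be proper and strictly semistable over $S$, with $\mathcal Y\otimes_SA$ projective over $A$. Then $Y=\mathcal Y\otimes_SK$ has property (P).*

*Proof.* The base changes of $\mathcal Y$ to $\mathcal O_K$ and to $k[[u]]$ are strictly semistable. They have the same log special fibre $Y_0$ over the standard log point. Put $Y^\flat=\mathcal Y\otimes_Sk((u))$.

By Tsuji [Ts], $H^i(Y_{\overline K},\mathbb Q_p)$ is semistable, and its $(\varphi,N)$-module is the Hyodo–Kato cohomology of $Y_0$.

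By Lazda–Pál [LP, Chapter 5], the rigid cohomology of $Y^\flat$ over the Robba ring is unipotent, and its $(\varphi,N)$-module is this same Hyodo–Kato cohomology.

By Chiarellotto–Lazda [CL, Theorem 5.1], the associated Weil–Deligne representation is compatible over $\mathbb Q$ with the $H^i_\ell(Y^\flat)$ for $\ell\ne p$, after Frobenius semisimplification. The latter are pure by (E), and they are identified with the $H^i_\ell(Y)$ by Corollary 2.2. ∎

**Proposition 6.2.** *Let $Y\to H$ be smooth and projective, with $H$ of finite type over $\mathbb Q$. For all sufficiently large $p$, all finite $K/\mathbb Q_p$ and all $x\in H(K)$, the fibre $Y_x$ has property (P).*

*Proof.* We use induction on the relative dimension, starting with the empty family, and then Noetherian induction on $H$. So we may assume that $H$ is smooth and integral, and we may replace it by any dense open subset. Treating components separately, we may also assume that $Y$ is integral.

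*Step 1: we may modify the generic fibre birationally.*

Let $Y'\to H$ be smooth and projective, with generic fibre birational to that of $Y$. By weak factorization [AKMW, AT], the two generic fibres are joined by a chain of blow-ups and blow-downs of smooth projective $\mathbb Q(H)$-varieties along smooth centres. Spread this chain out over a dense open subset of $H$.

The blow-up formula then gives
$$H^i_\ell(Y_x)\oplus Q_\ell\simeq H^i_\ell(Y'_x)\oplus Q'_\ell$$
for every prime $\ell$. Here $Q_\ell$ and $Q'_\ell$ are sums of terms $H^{i-2j}_\ell(Z_x)(-j)$, where $Z$ runs through the centres. The lists of terms do not depend on $\ell$.

By induction, the fibres $Z_x$ have property (P) for large $p$. So it suffices to treat $Y'$.

*Step 2: a log smooth compactification.*

Compactify $Y\to H$ and apply weak toroidalization [ADK, Theorem 1.1]. We obtain a birationally equivalent morphism $g:\overline Y\to B$ of smooth projective $\mathbb Q$-varieties. It is toroidal for strict normal crossings divisors $E'\subset\overline Y$ and $D\subset B$.

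Put $E=g^{-1}(D)_{\rm red}\subset E'$. Since $g$ is toroidal in characteristic zero, the map
$$g^*\Omega^1_B(\log D)\to\Omega^1_{\overline Y}(\log E')$$
is injective on the fibre at every point. It factors through $\Omega^1_{\overline Y}(\log E)$, so the same holds with $E$ in place of $E'$.

Spread these data out over some $\mathbb Z[1/M]$. We may assume that $\overline Y$ and $B$ are smooth and projective over this ring, that $D$ and $E=g^{-1}(D)_{\rm red}$ have relative strict normal crossings, and that the injectivity persists. Then $(\overline Y,E)\to(B,D)$ is log smooth [Ka1, 3.12].

By Step 1, we may assume that $H$ is open in $(B\setminus D)_{\mathbb Q}$ and that $Y=g^{-1}(H)$. From now on fix $p\nmid M$, a field $K$, and $x\in H(K)$.

*Step 3: there is $e\ge1$ such that $Y_x\otimes_KK'$ has property (P) whenever $e$ divides the ramification index $e'$ of $K'/K$.*

The point $x$ extends to an $\mathcal O_K$-point of $B$. Near the image of the closed point, choose étale coordinates $t_1,\dots,t_a$ such that the branches of $D$ through that point are given by $t_1,\dots,t_b$. Put
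$$w=\big(\operatorname{ord}_Kt_i(x)\big)_{i\le b}.$$
This is a point of the cone complex of $(B,D)$. Let $\Pi$ be its inverse image in the cone complex of $(\overline Y,E)$. It is a rational polyhedral complex, and it is compact because $E=g^{-1}(D)_{\rm red}$.

By the combinatorial semistable reduction theorem [KKMS, Chapter III], there is $e\geq1$ such that $e\Pi$ has a triangulation into unimodular lattice simplices. The same then holds for every positive multiple $e'$ of $e$, by the standard subdivision of a dilated simplex.

Let $K'/K$ have ramification index such an $e'$ and residue field $k'$. Choose a uniformizer of $K'$. It defines a surjection $S_1=W(k')[[u]]\to\mathcal O_{K'}$.

For $i\le b$, lift $t_i(x)$ to an element of $u^{e'w_i}S_1^\times$. Lift the other coordinates arbitrarily to $S_1$. By Hensel's lemma, these lifts define a morphism $\operatorname{Spec}S_1\to B$ lifting $x$. It is a morphism of log schemes when $S_1$ carries the log structure defined by $u$.

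Pull back $(\overline Y,E)$ along this morphism in the category of fine saturated log schemes. The result is proper and log smooth over $S_1$, hence log regular. Its log structure has Zariski local charts and is trivial where $u\ne0$. Its local cones are cones over cells of $e'\Pi$, and $u$ is the height function on them.

The triangulation therefore defines a proper log étale modification $\mathcal Y$, which is an isomorphism where $u\neq0$ [Ka2, §§9–10]. The scheme $\mathcal Y$ is log smooth over $S_1$. Along $u=0$ its characteristic monoids are of the form $\mathbb N^{j+1}$, with $u$ mapping to $(1,\dots,1)$.

So $\mathcal Y$ is strictly semistable over $S_1$, and its fibre over $K'$ is $Y_x\otimes_KK'$. Lemma 6.1 proves the claim.

*Step 4: descent to $K$.*

Purity over $K$ follows from Step 3.

For the traces, let $\sigma\in W_K^+$. Choose a finite Galois extension $L/K$ whose ramification index is divisible by $e$. Let $K'$ be the fixed field of $\sigma$ in $LK^{\rm nr}$.

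The closed subgroup of $\mathrm{Gal}(LK^{\rm nr}/K)$ generated by $\sigma$ maps isomorphically onto an open subgroup of $\mathrm{Gal}(K^{\rm nr}/K)=\widehat{\mathbb Z}$. Hence $K'/K$ is finite and $K'K^{\rm nr}=LK^{\rm nr}$.

So Step 3 applies to $K'$. Since $\sigma\in W_{K'}^+$, its traces are rational and independent of $\ell$. ∎

**Proof of Theorem B.** Smooth subvarieties of $\mathbb P^{2n+1}$ of degree at most $d$ are fibres of one smooth projective family over a $\mathbb Q$-scheme of finite type. To see this, stratify the coefficient space of §4 so that the universal family becomes flat, and keep the locus of smooth fibres. Proposition 6.2, Theorem A and Lemma 5.1 now give the first assertion.

For the second assertion, use the dichotomy of §5. Either $X$ lies in a projective space of dimension less than $2d(d-1)$, or $X$ is a complete intersection. In the first case, Proposition 6.2 gives a bound depending only on $d$. In the second, $p$-adic weight–monodromy holds for every $p$ by the main theorem of [BKV]. ∎

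## References

* [ADK] D. Abramovich, J. Denef, K. Karu, *Weak toroidalization over non-closed fields*, Manuscripta Math. 142 (2013).
* [AKMW] D. Abramovich, K. Karu, K. Matsuki, J. Włodarczyk, *Torification and factorization of birational maps*, J. Amer. Math. Soc. 15 (2002).
* [AT] D. Abramovich, M. Temkin, *Functorial factorization of birational maps for qe schemes in characteristic 0*, Algebra Number Theory 13 (2019).
* [AK] J. Ax, S. Kochen, *Diophantine problems over local fields I*, Amer. J. Math. 87 (1965).
* [BEL] A. Bertram, L. Ein, R. Lazarsfeld, *Vanishing theorems, a theorem of Severi, and the equations defining projective varieties*, J. Amer. Math. Soc. 4 (1991).
* [BKV] F. Binda, H. Kato, A. Vezzani, *On the p-adic weight-monodromy conjecture for complete intersections in toric varieties*, arXiv:2207.00369.
* [Br] S. S. Brown, *Bounds on transfer principles for algebraically closed and complete discretely valued fields*, Mem. Amer. Math. Soc. 204 (1978).
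* [CL] B. Chiarellotto, C. Lazda, *Around ℓ-independence*, Compos. Math. 154 (2018); with corrigendum, arXiv:1608.03796.
* [Co] P. J. Cohen, *Decision procedures for real and p-adic fields*, Comm. Pure Appl. Math. 22 (1969).
* [dJ] A. J. de Jong, *Smoothness, semi-stability and alterations*, Publ. Math. IHÉS 83 (1996).
* [De1] P. Deligne, *Théorie de Hodge I*, Actes du Congrès International des Mathématiciens (Nice, 1970).
* [De2] P. Deligne, *La conjecture de Weil II*, Publ. Math. IHÉS 52 (1980).
* [Den] J. Denef, *Geometric proofs of theorems of Ax–Kochen and Eršov*, Amer. J. Math. 138 (2016).
* [Fo] J.-M. Fontaine, *Représentations ℓ-adiques potentiellement semi-stables*, Astérisque 223 (1994).
* [IZ] K. Ito, H. Zou, *Semisimplicity, purity and Mumford–Tate conjecture for hyper-Kähler varieties*, arXiv:2610.07890.
* [It1] T. Ito, *Weight-monodromy conjecture over equal characteristic local fields*, Amer. J. Math. 127 (2005).
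* [It2] T. Ito, *Weight-monodromy conjecture for certain threefolds in mixed characteristic*, IMRN (2004); *Weight-monodromy conjecture for p-adically uniformized varieties*, Invent. Math. 159 (2005).
* [Ka1] K. Kato, *Logarithmic structures of Fontaine–Illusie*, in Algebraic Analysis, Geometry, and Number Theory (1989).
* [Ka2] K. Kato, *Toric singularities*, Amer. J. Math. 116 (1994).
* [KKMS] G. Kempf, F. Knudsen, D. Mumford, B. Saint-Donat, *Toroidal Embeddings I*, Lecture Notes in Math. 339 (1973).
* [KMM] J. Kollár, Y. Miyaoka, S. Mori, *Rational connectedness and boundedness of Fano manifolds*, J. Differential Geom. 36 (1992).
* [La] S. Lang, *On quasi algebraic closure*, Ann. of Math. 55 (1952).
* [LP] C. Lazda, A. Pál, *Rigid Cohomology over Laurent Series Fields*, Springer (2016).
* [LZ] Q. Lu, W. Zheng, *Compatible systems and ramification*, Compos. Math. 155 (2019).
* [Mu] D. Mumford, *Varieties defined by quadratic equations*, in Questions on Algebraic Varieties (CIME, 1969).
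* [Na] C. Nakayama, *Degeneration of ℓ-adic weight spectral sequences*, Amer. J. Math. 122 (2000).
* [Oc] T. Ochiai, *ℓ-independence of the trace of monodromy*, Math. Ann. 315 (1999).
* [RZ] M. Rapoport, T. Zink, *Über die lokale Zetafunktion von Shimuravarietäten*, Invent. Math. 68 (1982).
* [Sa] T. Saito, *Weight spectral sequences and independence of ℓ*, J. Inst. Math. Jussieu 2 (2003).
* [Sc] P. Scholze, *Perfectoid spaces*, Publ. Math. IHÉS 116 (2012).
* [Sch] H. Schoutens, *Mixed characteristic homological theorems in low degrees*, arXiv preprint (November 2002).
* [ST] J.-P. Serre, J. Tate, *Good reduction of abelian varieties*, Ann. of Math. 88 (1968).
* [SGA1] A. Grothendieck, *Revêtements étales et groupe fondamental*, Lecture Notes in Math. 224 (1971).
* [TY] R. Taylor, T. Yoshida, *Compatibility of local and global Langlands correspondences*, J. Amer. Math. Soc. 20 (2007).
* [Te] T. Terasoma, *Monodromy weight filtration is independent of ℓ*, preprint (1998).
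* [Ts] T. Tsuji, *p-adic étale cohomology and crystalline cohomology in the semi-stable reduction case*, Invent. Math. 137 (1999).
* [We] P. Wear, *Perfectoid covers of abelian varieties and the weight-monodromy conjecture*, arXiv:2303.05610.
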